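# Superintegrable metrics on the sphere: integrals of Kowalewski type

Claude

*Autonomous unpublished manuscript*

### Introduction

A geodesic of the round sphere is determined by its angular momentum, which is polynomial in the momenta. This paper asks which other metrics on the sphere have a full set of polynomial conserved quantities. If $H$ is the kinetic energy of a metric on a surface, an *integral* will mean a function $F$ on the cotangent bundle, polynomial in the momenta, such that

(i) $$\{H,F\}=0 .$$

The homogeneous parts of an integral are again integrals. The metric is *superintegrable* if it has two integrals that, together with $H$, are functionally independent. Its *least degree* is the smallest degree of an integral that is not a polynomial in $H$.

On a closed surface superintegrability makes the geodesics close up (see [4, §8.2] and [5, §3.2]). The natural candidates are therefore the *Zoll metrics*, all of whose geodesics are simple closed curves of length $2\pi$. Guillemin [9] showed that the round metric has Zoll deformations depending on an arbitrary odd function. Very few of them have been known to be superintegrable.

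The known examples are surfaces of revolution. Up to scale, the metrics of revolution with closed geodesics are the *Tannery metrics* [2, Ch. 4]

(ii) $$g=(\rho+h(x))^2\frac{dx^2}{1-x^2}+(1-x^2)\,d\psi^2,\qquad -1<x<1,\quad \psi\in\mathbb R/2\pi\mathbb Z .$$

Here $\rho$ is a positive rational number, $h$ is smooth and odd, and $\rho+h>0$. The metric is smooth at the poles when $\rho=1$ and $h$ is smooth on $[-1,1]$ with $h(1)=0$.

Matveev and Shevchishin [16] found superintegrable examples with a cubic integral, and that case is the subject of the recent paper [6]. Valent [19], [20] constructed examples of every degree, which give Zoll metrics in odd degrees. Problem 49 in the list of Bolsinov, Konyaev and Matveev [4] asks which Tannery metrics are superintegrable with an additional integral of degree at least four.

Without rotational symmetry we know of no earlier example on a closed surface. Kiyohara's Zoll metrics [12] have an integral of high degree, but Matveev [15] proved that they are not superintegrable. A superintegrable system on the sphere with no integral of degree one or two is requested in [5, §3.2]. The request there is for a nonconstant potential, and we shall treat the corresponding question for geodesic flows. We prove the following.

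(1) *A Tannery metric is superintegrable if and only if*

(iii) $$h(x)=\sum_{k=1}^{l}\frac{r_k\,x}{\sqrt{1-\mu_k(1-x^2)}}$$

*with rational $r_k$ and with $\mu_k\in\mathbb C\setminus[1,\infty)$.* We also compute the lowest degree of an additional integral. This solves Problem 49. Such sums, with real $\mu_k$ and integer weights, first appeared in Valent's examples.

(2) *For every odd $k\ge3$ there are real-analytic superintegrable metrics on the sphere of least degree $k$.* They have no Killing field and no nontrivial quadratic integral.

(3) *Every Zoll metric sufficiently close to the round metric is, up to isometry, a $C^\infty$ limit of real-analytic superintegrable metrics whose least degrees tend to infinity.*

Thus the superintegrable metrics of revolution form explicit finite-parameter families, while in general superintegrable metrics are dense among the Zoll metrics near the round one. We make no claim about density far from the round metric.

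The rotating factors used below are modelled on Jurdjevic's account of Kowalewski's top [11], and other parts of the method resemble it. There the problem is lifted to the isometry group of a space form and written in complex variables on its Lie algebra. The extra integral comes from a polynomial $q$ in the isotropic variable $H_1+iH_2$ and its companions. This $q$ is not conserved but only rotates, $dq/dt=-iH_3q$. The integrable cases are then detected by Laurent series whose leading coefficients are isotropic.

Each of these features has an analogue here. On a surface of revolution every integral is built from rotating factors, and (iii) says that their rotations cancel that of $e^{-im\psi}$. In general, we replace the angular momentum by a complex momentum on the frame bundle $\mathrm{SO}_3(\mathbb R)$, given by a Laurent series with isotropic leading term. Correcting it by polynomials in isotropic variables produces real integrals.

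Two other ideas are borrowed. The description of Zoll metrics by Lagrangian surfaces in a complex manifold is due to LeBrun and Mason [14]; for the related view of first integrals as holomorphic functions see [3]. Approximation of flows by shears is the method of Andersén–Lempert [1] and Forstnerič–Rosay [8], carried over to quadrics in [18].

Section 1 proves (1) and is independent of the rest. Section 2 constructs Zoll metrics from the complex momentum and describes all their integrals. Section 3 proves (2), and Sections 4 and 5 prove (3).

## 1. Surfaces of revolution: rotating factors

For the metric (ii) put $J=p_\psi$ and $y=(1-x^2)p_x/(\rho+h)$, so that $2H=(y^2+J^2)/(1-x^2)$. The level $2H=1$ is given by $x^2+y^2+J^2=1$. In the time $\tau$ defined by $dt=(\rho+h)\,d\tau$, the flow on this level is

$$x'=y,\qquad y'=-x,\qquad J'=0,\qquad \psi'=\frac{(\rho+h)J}{1-x^2}. \tag{1}$$

An integral that does not depend on $\psi$ is a polynomial in $H$ and $J$. Indeed, we may take it homogeneous. By (1) it is constant on the circles $J=\text{const}$. Its restriction to $x=0$ is therefore a form in $(y,J)$ that is even in $y$, and this restriction determines it.

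LEMMA 1. *Let $\mu\in\mathbb C$. Let $v(x)$ satisfy $v^2=1-\mu(1-x^2)$ on an interval, and be either continuous and nowhere zero, or equal to $\pm x$. Put*
$$q_v=\frac{y+ivJ}{\sqrt{1-x^2}} .$$
*Then $q_vq_{-v}=2H-\mu J^2$, and along* (1)
$$q_v'=i\,\frac{x}{v}\,\frac{J}{1-x^2}\,q_v. \tag{2}$$

*Proof.* The first identity is immediate. We have $v'=\mu xy/v$. Using $y^2+J^2=1-x^2$ and $1-v^2=\mu(1-x^2)$, we get
$$(y+ivJ)'=-x+\frac{i\mu xyJ}{v}=(y+ivJ)\left(-\frac{xy}{1-x^2}+\frac{ixJ}{v(1-x^2)}\right).$$
The first term in the last bracket is $(\log\sqrt{1-x^2})'$. This gives (2).

It follows that $e^{-im\psi}J^a\prod_kq_{v_k}$ is an integral if and only if

$$m(\rho+h)=\sum_k\frac{x}{v_k}. \tag{3}$$

For $\mu\notin[1,\infty)$ let $v_\mu$ denote the principal square root of $1-\mu(1-x^2)$. It is even, analytic and nowhere zero on $[-1,1]$, and $v_\mu(1)=1$. The function $1$ and the functions $x/v_\mu$ are linearly independent, since different values $\mu\neq0$ give different branch points.

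THEOREM 1. *The metric* (ii) *is superintegrable if and only if $h=\sum_{k=1}^l r_kx/v_{\mu_k}$, where $l\geq 0$, the $\mu_k\in\mathbb C\setminus[1,\infty)$ are distinct, the $r_k$ are nonzero rationals, and the set of pairs $(\mu_k,r_k)$ is invariant under conjugation. If $m_0$ is the least common denominator of $\rho,r_1,\dots,r_l$, then the lowest degree of an integral that is not a polynomial in $H$ and $J$ is*
$$d_0=m_0\Big(\rho+\sum_k|r_k|\Big).$$
*The metric is smooth on the sphere exactly when $\rho=1$, $\sum r_k=0$, and then its integrals are smooth there too.*

*Proof.* Suppose that $h$ has the stated form. Take $m_0\rho$ factors $q_x$, and for each $k$ take $m_0|r_k|$ factors $q_v$ with $v=(\operatorname{sgn}r_k)v_{\mu_k}$. Then (3) holds with $m=m_0$, and we obtain a complex integral of degree $d_0$. Its real part has nonzero $\psi$-derivative almost everywhere, so it is independent of $H$ and $J$.

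Conversely, let $F$ be a homogeneous integral of degree $d$ that is not a polynomial in $H$ and $J$. Its Fourier components in $\psi$ are integrals. After a conjugation, one of them is $e^{-im\psi}f(x,y,J)\not\equiv0$ with $m>0$.

The substitution $(\psi,y)\to(-\psi,-y)$ reverses time in (1), so $e^{im\psi}f(x,-y,J)$ is also an integral. The product of the two is nonzero and independent of $\psi$. Hence, with constants $C\ne0$ and $\mu_k\in\mathbb C$,
$$f(x,y,J)\,f(x,-y,J)=C\,J^{2a}\prod_{k=1}^{d-a}(2H-\mu_kJ^2).$$
By unique factorization of binary forms, for each $x$ we have
$$f=b\,J^a\prod_kq_{v_k},\qquad v_k^2=1-\mu_k(1-x^2),\qquad b^2=\pm C .$$

Different values of $\mu$ give different values of $v^2$. By continuity of roots, the multiplicities of $q_v$ and $q_{-v}$ belonging to a given $\mu$ are therefore locally constant wherever $v\neq0$. Away from finitely many points $b$ is locally constant as well, and (3) holds.

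Collect the terms of (3) according to the value of $\mu$.

- A value $\mu\notin[1,\infty)$ contributes $n_\mu x/v_\mu$, with the same integer $n_\mu$ on all of $(-1,1)$.
- For $\mu>1$, the function $v$ vanishes at two nonzero points, near which all other terms of (3) are bounded. Each of the three remaining intervals ends at one of these points. Since $h$ is bounded near them, this value contributes nothing.
- The value $\mu=1$ contributes an integer constant on each side of $x=0$. The other terms vanish at $0$, so both constants equal $m\rho$.

Thus $mh=\sum n_\mu x/v_\mu$, and $n_{\bar\mu}=n_\mu$ because $h$ is real. By linear independence $m$ is a multiple of $m_0$. Counting factors gives $d\ge m\rho+\sum|n_\mu|\ge d_0$.

Finally, $h(1)=\sum r_k$, which gives the condition for smoothness. In the smooth case let $\gamma^t$ be the geodesic flow, with $t>0$ small. Near the unit circle over a pole, $F\circ\gamma^t$ is smooth and agrees with $F$ where $J\neq0$. So $F$ extends smoothly, and the extension is polynomial by continuity. This proves the theorem.

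*Remark.* For small real $\mu\ne0$, the choice $\rho=1$, $h=(x/v_\mu-x)/m$ gives a Zoll metric with $d_0=m+2$. Every degree $d_0\ge3$ therefore occurs on the smooth sphere, including the even ones.

## 2. Zoll metrics and the complex momentum

Let $S\subset\mathbb R^3$ be the unit sphere, with its round metric $g_0$. With the complex bilinear scalar product, put
$$Q=\{y\in\mathbb C^3:\ y\cdot y=1\},\qquad \omega_y(\xi,\eta)=\det(y,\xi,\eta).$$
This is a complexified co-adjoint orbit of $G=\mathrm{SO}_3(\mathbb R)$. The form $\omega$ is closed and changes sign under $y\to-y$.

*Lagrangian spheres.* Each point of $Q$ is uniquely $\sqrt{1+|Y|^2}\,\sigma+iY$, with $\sigma\in S$ and $Y$ real and orthogonal to $\sigma$. Write $Y=\sinh r\,\sigma'$ with $|\sigma'|=1$, and put $\sigma''=\sigma\times\sigma'$. Differentiation gives
$$\omega=(\sigma'\cdot d\sigma+i\,dr)\wedge(\cosh r\;\sigma''\cdot d\sigma+i\sinh r\;\sigma''\cdot d\sigma').$$
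Since $d(\sigma''\cdot d\sigma)=(\sigma'\cdot d\sigma)\wedge(\sigma''\cdot d\sigma')$, we obtain

$$\operatorname{Im}\omega=d\big((\sigma\times Y)\cdot d\sigma\big). \tag{4}$$

Consider a graph $Y=Y(\sigma)$ that is invariant under $y\to-y$. By (4), $\omega$ is real on it if and only if $(\sigma\times Y)\cdot d\sigma=df$ for an odd real function $f$ on $S$. The graph is then the image $\Sigma_f$ of

$$\iota_f(\sigma)=\sqrt{1+|\nabla f|^2}\,\sigma+i\,\nabla f\times\sigma. \tag{5}$$

*The frame bundle.* Write $R\in G$ as a frame $(e_1,e_2,e_3)$ over the point $x=e_3$. Let $R^\theta$ be the frame turned through the angle $\theta$ about $e_3$, and let $V$ be the generator of this rotation, so that $Ve_1=e_2$ and $Ve_2=-e_1$.

A function or form $w$ on $G$ has Fourier components $w_j$, which $R\to R^\theta$ multiplies by $e^{ij\theta}$. We say that $w$ has *order at most $d$* if $w_j=0$ for $j>d$. We call $w$ *odd* or *even* according to the parity of the $j$ that occur. The isotropic vector $n=e_1-ie_2$ has only the component $j=1$.

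For a metric $e^{2\varphi}g_0$ we identify $R$ with the unit covector $e^\varphi e_2$. The Liouville form is then $\alpha=e^\varphi e_2\cdot dx$, and the geodesic flow spans the kernel of $d\alpha$. A smooth function on $G$ that is constant along this flow will be called *invariant*. Homogeneous integrals of degree $d$ correspond to invariant functions whose components lie in $\{-d,-d+2,\dots,d\}$.

The next lemma is the classical observation behind Kolokoltsov's theorem [13].

LEMMA 2. *Let $w$ be invariant and of order at most $d$. If $d\ge0$, then $w_d=p(e^\varphi n)$ for a homogeneous polynomial $p$ of degree $d$. If $d<0$, then $w=0$.*

*Proof.* The geodesic vector field is the sum of two operators that shift components by $\pm1$. The component $d+1$ of the invariance equation says that the raising operator annihilates $w_d$. In isothermal coordinates this is the Cauchy–Riemann equation. It says that $w_d$, extended to the cotangent bundle with homogeneity $d$, is a holomorphic section of the $d$-th power of the tangent bundle of $\mathbb{CP}^1$. This condition depends only on the conformal class.

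For $d<0$ there are no nonzero sections, and all components of $w$ vanish in turn. For $d\ge0$ the sections form a space of dimension $2d+1$. In the round case $e_1=(n+\bar n)/2$ is invariant, so the forms $p(n)$ are such sections. They span a space of dimension $2d+1$. Evaluation at the covector $e^\varphi e_2$ gives the assertion.

LEMMA 3. *Let $L:G\to Q$ be smooth, odd and of order at most $1$, with $L_1=cn/2$ for a function $c$ on $S$. Then $\beta=i_VL^*\omega$ has order at most $1$, and $\beta_1=-\tfrac c2\,n\cdot dx$.*

*Proof.* Let $\partial$ be a local vector field commuting with $V$. Then $\beta(\partial)=\det(L,VL,\partial L)$ is odd. Its component $3$ is $\det(L_1,iL_1,\partial L_1)=0$. Its component $1$ is $-2i\det(L_1,L_{-1},\partial L_1)$.

Modulo $n$ we have $\partial L_1\equiv-\frac c2(n\cdot\partial x)e_3$. Moreover $e_3\times L_1=iL_1$, and $2L_1\cdot L_{-1}=1$ because $L\cdot L=1$. Hence the last determinant equals $-\frac{ic}{4}\,n\cdot\partial x$, which proves the lemma.

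*The construction.* Given $f$, we look for real functions $s$ (odd) and $u$ (even) on $G$. Set
$$\Lambda=\sqrt{1-s^2}\,(\cos u\;e_1+\sin u\;e_2)+s\,e_3,\qquad L=\iota_f\circ\Lambda .$$
Let $H_j=e_j\cdot L$ be the components of $L$ in the moving frame, and put $W=H_1+iH_2$. Then $L$ and $H_3$ are odd, and $W$ is even. We require that

$$H_3\text{ have order}\le-1,\qquad \log W\text{ have order}\le0,\qquad \varphi:=(\log W)_0\text{ be real}. \tag{6}$$

For $f=0$ a solution is $s=u=0$, and $L=e_1$ is the angular momentum. The first part of the next theorem is a version of the construction in [14]. We prove it because we need the explicit form.

THEOREM 2. *There is a $C^4$-ball $\mathcal U$ about $0$, in the space of smooth odd real functions on $S$, such that the following hold for $f\in\mathcal U$.*

(a) *Conditions* (6) *have a unique solution that is small in the Sobolev space $H^1$ on each fibre of $G\to S$. It is smooth, it is real-analytic if $f$ is, and it depends continuously on $f$ in the $C^\infty$ topology.*

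(b) *The metric $g_f=e^{2\varphi}g_0$ is Zoll, and the orbits of its geodesic flow are the fibres of $L:G\to\Sigma_f$.*

(c) *The restrictions to $G$ of the real integrals of degree at most $d$ are exactly the functions $p(L)$, where $p$ is a polynomial of degree at most $d$ that is real on $\Sigma_f$.*

*Proof.* (a) Fix $R$, and regard $s$ and $u$ as functions of $\theta$ of class $H^1$. Conditions (6) ask for a zero of the map
$$(s,u)\mapsto\big((H_3)_{>0},\ (\log W)_{>0},\ \operatorname{Im}(\log W)_0\big),$$
where the subscript $>0$ denotes the sum of the positive components.

For $f=0$ we have $H_3=s$ and $\log W=iu+\frac12\log(1-s^2)$. The derivative of the map at the origin is $(s_{>0},iu_{>0},u_0)$. This is an isomorphism, because $s$ and $u$ are real and $s$ is odd.

For every $k\geq 1$ the map is jointly $C^k$ in $(f,R,s,u)$ when $f$ ranges over $C^{k+3}$. For analytic $f$ it is analytic in $(R,s,u)$. The implicit function theorem, applied uniformly on the compact group $G$, gives solutions $(s_R,u_R)$ with the same dependence on $f$ and $R$.

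By uniqueness, replacing $R$ with $R^\theta$ shifts the solution by $\theta$. So the values $s_R(0)$ and $u_R(0)$ define the required functions on $G$. They are $C^1$-small if $\mathcal U$ is small.

(b) By (6), both $W$ and $H_1-iH_2=(1-H_3^2)/W$ have order at most $0$, and $W_0=e^\varphi$. Since
$$L=\tfrac12Wn+\tfrac12(H_1-iH_2)\bar n+H_3e_3,$$
the map $L$ has order at most $1$, with

$$L_1=\tfrac12e^\varphi n. \tag{7}$$

The form $\beta=i_VL^*\omega$ is odd, and it is real because $\omega$ is real on $\Sigma_f$. Lemma 3 now gives $\beta=-e^\varphi e_1\cdot dx=\mathcal L_V\alpha$. Therefore $L^*\omega-d\alpha$ is invariant under $V$. It also changes sign under $R\to R^\pi$, so

$$L^*\omega=d\alpha. \tag{8}$$

The map $\Lambda$ is $C^1$-close to $e_1$, so it is a fibration by circles, and $\iota_f^*\omega$ is an area form. By (8) the fibres are the orbits of the geodesic flow. They project to simple curves close to great circles.

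By Stokes' theorem these curves have a common length $T$. The fibration has Euler number $\pm2$, so $2T=\int_S\iota_f^*\omega=4\pi$.

(c) If $p$ has degree at most $d$, then $p(L)$ is invariant and of order at most $d$. If it is also real, its components lie between $-d$ and $d$. Its even and odd parts are then restrictions of homogeneous integrals of degree at most $d$.

Conversely, let $w$ be invariant and of order at most $d$. By Lemma 2 and (7), subtracting a homogeneous polynomial of degree $d$ in $L$ lowers the order of $w$. After $d+1$ steps the order is negative, and the remainder vanishes by Lemma 2. The proof is complete.

## 3. Isotropic shears and the degrees of integrals

By Theorem 2 it is enough to find spheres $\Sigma_f$ on which many polynomials are real.

A holomorphic function $h$ on $Q$ has the Hamiltonian field $X_h=y\times\nabla h$, which satisfies $i_{X_h}\omega=-dh$. Let $\nu\in\mathbb C^3$ be isotropic, put $\lambda=\nu\cdot y$, and let $h$ be an odd polynomial in $\lambda$. Then $\lambda$ is constant along $X_h$. With $\tau=h'(\lambda)$, the time-one map is

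$$y\mapsto y+\tau\;y\times\nu+\tfrac12\tau^2\lambda\,\nu. \tag{9}$$

We call (9) a *shear*. The shears generate a group $\Gamma$ of polynomial automorphisms of $Q$ that preserve $\omega$ and commute with $y\to-y$.

Suppose that $\Phi\in\Gamma$ and $\Phi(S)=\Sigma_f$ with $f\in\mathcal U$. By (4) and (5), this holds whenever $\Phi$ is sufficiently close to the identity near $S$. Then $f$ is real-analytic. The three components of $\Phi^{-1}$ are polynomials that are real on $\Sigma_f$, and $\Phi^{-1}\circ L:G\to S$ is a submersion. So *$g_f$ is real-analytic and superintegrable*.

To control degrees, use the coordinates $a=y_1+iy_2$, $b=y_1-iy_2$, $z=y_3$, in which $Q$ is given by $ab+z^2=1$. For odd $k\ge3$ and $\varepsilon\ne0$, take $\nu=(1,i,0)$ and $\tau=-i\varepsilon\lambda^{k-1}$. The resulting shear $E=E_{k,\varepsilon}$ sends $(A,B,Z)$ to

$$a=A,\qquad z=Z+\varepsilon A^k,\qquad b=B-2\varepsilon ZA^{k-1}-\varepsilon^2A^{2k-1}. \tag{10}$$

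LEMMA 4. *A polynomial $p$ of degree $d<k$ that is real on $E(S)$ is constant on $Q$.*

*Proof.* Assume $p\not\equiv0$ on $Q$. Eliminate $b=(1-z^2)/a$ and write $p=\sum_lp_l(z)a^l$. If $p_l\ne0$ has degree $j$, then

$$l\ge-d,\qquad -j/2\le l\le d-j. \tag{11}$$

In the same way write $P=p\circ E=\sum_lP_l(Z)A^l$. The substitution (10) does not lower the exponent of $A$, so $P_l=0$ for $l<-d$. On $S$ the coordinate $Z$ is real and $\bar A=(1-Z^2)/A$. Since $P$ is real on $S$, we get $P_{-l}=(1-Z^2)^l\bar P_l$. Hence $P_l=0$ for $l>d$ as well.

Give $z$ and $Z$ the weight $k$, and give $a$ and $A$ the weight $1$. The substitution $z=Z+\varepsilon A^k$ is homogeneous. Let $\delta$ be the top weight occurring in $p$. Each monomial of weight $\delta$ is the leading term of its $p_l(z)a^l$, so it satisfies (11).

There is only one such monomial. For if $z^ja^l$ and $z^{j'}a^{l'}$ both had weight $\delta$, with $j'>j$, then
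$$l'=l-k(j'-j)\le k-1-j-k(j'-j)\le-j',$$
which contradicts $l'\ge-j'/2$.

Consequently $A^\delta$ occurs in $P$ with a nonzero coefficient, and so $\delta\le d<k$. By (11), a coefficient $p_l$ of degree $j\ge1$ would give a term of weight $kj+l\ge kj-\lfloor j/2\rfloor\ge k$. So all the $p_l$ are constant, and they vanish for $l<0$. Thus $P$ is a polynomial in $A$ alone. Being real on $S$, it is constant.

THEOREM 3. *Let $k\ge3$ be odd, let $\varepsilon\ne0$ be small, and define $f$ by $\Sigma_f=E_{k,\varepsilon}(S)$. Then $g_f$ is a real-analytic superintegrable Zoll metric of least degree exactly $k$. It has three integrals, of degrees $k$, $2k-1$ and $2k-1$, whose values determine the oriented geodesic.*

*Proof.* Inverting (10) gives
$$A=a,\qquad Z=z-\varepsilon a^k,\qquad B=b+2\varepsilon za^{k-1}-\varepsilon^2a^{2k-1}.$$
The odd polynomials $Z$, $(A+B)/2$ and $(A-B)/2i$ are real on $\Sigma_f$ and separate its points. Theorem 2 turns them into the three integrals. By Theorem 2(c) and Lemma 4, every integral of degree less than $k$ is constant on $G$. Its homogeneous parts are therefore multiples of powers of $H$.

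## 4. Approximation by shears

We now show that the spheres $\Phi(S)$, $\Phi\in\Gamma$, are dense among the $\Sigma_f$. Two standard facts will be used; both can be found in [7].

The first is the Oka–Weil theorem. A function holomorphic near a polynomially convex compact set in $\mathbb C^N$ is a uniform limit of polynomials on some neighbourhood of that set.

The second is the product formula. Let $X_j$ be finitely many complete holomorphic vector fields, and let $c_j(t)$ be continuous. The time-one map of $\sum c_j(t)X_j$ is a limit of compositions of flows of the $X_j$, uniformly on compact subsets of its domain.

THEOREM 4. *If $\mathcal U$ is small enough, then every $f\in\mathcal U$ is the $C^\infty$ limit of a sequence $f_N$ such that $g_{f_N}$ is real-analytic, superintegrable, and of least degree greater than $N$.*

*Proof.* Odd polynomials are dense in $\mathcal U$, so we may assume that $f$ is real-analytic. Put
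$$K=\{(t,y):\ 0\le t\le1,\ y\in\Sigma_{tf}\}\subset\mathbb C\times Q\subset\mathbb C^4 .$$
The set $K$ lies in a real-analytic totally real submanifold of maximal dimension in $\mathbb C\times Q$. So there is a holomorphic function $h(t,y)$ near $K$, odd in $y$, with
$$h(t,\iota_{tf}(\sigma))=-if(\sigma).$$
We extend it to a neighbourhood of $K$ in $\mathbb C^4$ by means of $y\mapsto y/\sqrt{y\cdot y}$.

Contract $\operatorname{Im}\omega$ with the velocity $\partial_t\iota_{tf}$ and pull back to $S$. By (4) the result is $df$. The field $X_{h(t,\cdot)}$ gives $-d\operatorname{Im}h=df$ as well. Since $\Sigma_{tf}$ is Lagrangian for $\operatorname{Im}\omega$, the two fields differ by a field tangent to $\Sigma_{tf}$. Hence the flow of $X_h$ exists near $S$ for $0\le t\le1$, and its time-one map carries $S$ onto $\Sigma_f$.

Next we check that $K$ is polynomially convex, by an argument familiar from [10]. For small $\mathcal U$, formula (5) exhibits $K$ as a graph $\{\xi+i\chi(\xi)\}$ over a compact subset of $\mathbb R^4$, where $\chi$ has Lipschitz constant less than $1$. Extend $\chi$ to $\mathbb R^4$ with the same constant, by Kirszbraun's theorem.

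Given $\xi+i\eta\notin K$, put $w_0=\xi+i\chi(\xi)$ and consider the entire function $\exp(-(w-w_0)\cdot(w-w_0))$. Its modulus is less than $1$ on $K\setminus\{w_0\}$, equals $1$ at $w_0$, and equals $\exp|\eta-\chi(\xi)|^2$ at $\xi+i\eta$. It therefore separates $\xi+i\eta$ from $K$.

By the Oka–Weil theorem, $h$ is a uniform limit near $K$ of polynomials in $(t,y)$. Taking odd parts, we may suppose that they are odd in $y$. Their time-one maps converge to that of $h$, uniformly near $S$.

On $Q$, an odd polynomial in $y$ is a sum of harmonic forms of odd degrees. The harmonic forms of degree $k$ are spanned by the powers $(\nu\cdot y)^k$ with $\nu$ isotropic. By the product formula, each of these time-one maps is thus a uniform limit near $S$ of elements of $\Gamma$.

Uniform convergence of holomorphic maps near $S$ implies $C^\infty$ convergence on $S$. We obtain $\Phi_N\in\Gamma$ such that $\Phi_N(S)=\Sigma_{\tilde f_N}$ and $\tilde f_N\to f$.

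Finally, choose an odd $k>N\deg\Phi_N$ with $k\geq 3$. Define $f_N$ by $\Sigma_{f_N}=\Phi_NE_{k,\varepsilon}(S)$, taking $\varepsilon=\varepsilon_N\ne0$ so small that still $f_N\to f$. By Section 3, $g_{f_N}$ is real-analytic and superintegrable.

Let $p$ have degree at most $N$ and be real on $\Sigma_{f_N}$. Then $p\circ\Phi_N$ has degree less than $k$ and is real on $E_{k,\varepsilon}(S)$. By Lemma 4 it is constant. Theorem 2(c) completes the proof.

## 5. Zoll metrics near the round metric

It remains to see that the metrics $g_f$ include all Zoll metrics near $g_0$. We use the following theorem of LeBrun and Mason [14].

*The unoriented geodesics of a smooth Zoll metric on the sphere form a smoothly embedded surface in the complement of a nonsingular conic in $\mathbb{CP}^2$. For each point $x$, the map sending a direction at $x$ to its geodesic extends holomorphically to the disc with coordinate $e^{-2i\theta}$. This disc meets the conic only at its centre, and transversally.*

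Write the conic as $y\cdot y=0$. Its complement is $Q/\pm1$. If $D$ is a lift of a disc to $\mathbb C^3\setminus\{0\}$, then $D/\sqrt{D\cdot D}$ is $e^{i\theta}$ times a holomorphic function of $e^{-2i\theta}$. Since a fibre generates $\pi_1(G)$, the signs can be chosen consistently. So for every Zoll metric $e^{2\varphi}g_0$,

$$\text{there is a smooth odd invariant map }L:G\to Q\text{ of order at most }1. \tag{12}$$

What has to be added is that $L$ is close to $e_1$ when the metric is close to $g_0$.

THEOREM 5. *Every Zoll metric in some $C^\infty$-neighbourhood of $g_0$ is isometric to $g_f$ for some $f\in\mathcal U$.*

*Proof.* It suffices to treat the late terms of a sequence of Zoll metrics converging to $g_0$. Uniformization depends continuously on the metric, so we may write them as $e^{2\varphi_m}g_0$ with $\varphi_m\to0$ in $C^\infty$. Let $L=L^{(m)}$ be given by (12).

*Normalization.* By Lemma 2, $L_1=\frac12e^{\varphi_m}Tn$ for a constant matrix $T$. From $L\cdot L=1$ we get $L_1\cdot L_1=0$ and $2L_1\cdot L_{-1}=1$. So $T$ sends nonzero isotropic vectors to nonzero isotropic vectors.

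It follows that $T^tT=c_m^2I$. Here $c_m\ne0$, since otherwise $T$ would have rank at most one and would annihilate an isotropic vector. After a complex orthogonal transformation,

$$L_1=\tfrac12c_me^{\varphi_m}n. \tag{13}$$

*Convergence.* Average $e_1$ along each closed orbit and normalize the result. This defines odd invariant maps $\Lambda_m:G\to S$ that converge to $e_1$ in $C^\infty$. For large $m$ they are fibrations whose fibres are the orbits. Write $L/c_m=\iota_m\circ\Lambda_m$, where $\iota_m:S\to\mathbb C^3$ is smooth and odd.

For an odd function $w$ on $S$, let $N_mw(\sigma)$ be the mean of $(w\circ\Lambda_m)_1$ over the orbit $\Lambda_m^{-1}(\sigma)$. If $R_m(\sigma,t)$ parametrizes that orbit by arc length, then
$$N_mw(\sigma)=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}e^{-i\theta}\,w\big(\Lambda_m(R_m(\sigma,t)^\theta)\big)\,d\theta\,dt .$$
Let $N_\infty$ be the corresponding operator for the round metric. By (13), $N_m\iota_m\to N_\infty(\mathrm{id})$ in $C^\infty$.

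For the round metric the argument of $w$ is $\cos\theta\;\sigma+\sin\theta\;e_2(t)$. Thus $(t,\theta)$ are polar coordinates about $\sigma$ on each of the intervals $0\le\theta\le\pi$ and $\pi\le\theta\le2\pi$. On harmonics of odd degree $k=2j+1$, the operator $N_\infty$ is multiplication by the coefficient of $e^{i\theta}$ in the Legendre polynomial $P_k(\cos\theta)$, namely
$$4^{-k}\binom{2j}{j}\binom{2j+2}{j+1}\sim\frac2{\pi k}.$$
Hence $N_\infty$ is an isomorphism from the odd part of $H^s(S)$ onto the odd part of $H^{s+1}(S)$, for every $s$.

For large $m$, the maps $(t,\theta)\mapsto\Lambda_m(R_m(\sigma,t)^\theta)$ still send $\theta=0$ to $\sigma$ and $\theta=\pi$ to $-\sigma$. They converge in $C^\infty$ to the round polar coordinates. So on each of the two intervals they lift to diffeomorphisms onto the sphere blown up at $\pm\sigma$.

Changing variables, we see that $N_m$ has a kernel $k_m(\sigma,\tilde\sigma)/|\sigma\times\tilde\sigma|$. The functions $k_m$ are smooth in polar coordinates about $\tilde\sigma=\pm\sigma$, and in those coordinates they converge in $C^\infty$ to the round one. On odd functions, the singularity at $\tilde\sigma=-\sigma$ can be moved to the diagonal.

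On a surface, a kernel of this kind defines a pseudodifferential operator of order $-1$. Its norm from $H^s$ to $H^{s+1}$ is bounded by finitely many derivatives of the numerator [17, Ch. VI]. Therefore $N_m\to N_\infty$ in each of these norms, and $\iota_m\to\mathrm{id}$ in $C^\infty$.

In particular $c_m^{-2}=\iota_m\cdot\iota_m\to1$. Changing the sign of $L$ if necessary, we have $c_m\to1$ and $L^{(m)}\to e_1$.

*Reality.* Both $L^*\omega$ and $d\alpha$ are pulled back from $S$ by $\Lambda_m$, and the second comes from an area form. Thus $L^*\omega=\kappa\,d\alpha$ with $\kappa$ invariant. Contraction with $V$ gives
$$i_VL^*\omega=-\tfrac12\kappa\,e^{\varphi_m}(n\cdot dx+\bar n\cdot dx).$$
By Lemma 3 and (13), $\kappa$ has order at most $0$ and $\kappa_0=c_m$. Lemma 2, applied to $\kappa-c_m$, gives $\kappa=c_m$. The integral of $\omega$ over $L(G)$ is $4\pi$, and $d\alpha$ is real. So $c_m$ is real, and it is positive for large $m$.

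Consequently $\omega$ is real on the symmetric sphere $L(G)$, and this sphere tends to $S$. Thus $L(G)=\Sigma_{f_m}$ with $f_m\to0$.

By (13), $H_3$ has order at most $-1$, and $W$ has order at most $0$ with $W_0=c_me^{\varphi_m}$. Since $W$ is close to $1$, conditions (6) hold. Uniqueness in Theorem 2(a) gives $g_{f_m}=c_m^2e^{2\varphi_m}g_0$. Comparing the lengths of geodesics gives $c_m=1$, and the theorem follows.

Theorems 4 and 5, together with the continuity of $f\mapsto g_f$, give the last result stated in the introduction.

THEOREM 6. *There is a $C^\infty$-neighbourhood of the round metric on the two-sphere in which every Zoll metric is, up to isometry, a $C^\infty$ limit of real-analytic superintegrable Zoll metrics whose least degrees tend to infinity.*
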